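\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm{d}}

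\title{Curvature-Free Linearization and a Random Separation Theorem\\ on Hadamard Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any $n$ points of a Hadamard manifold embed into a Hilbert space with distortion $O(\sqrt{\ln n})$, whatever the dimension, the curvature and the diameter.
This improves on Bourgain's bound $O(\ln n)$, which is sharp for general Hadamard spaces.
We also prove a random separation theorem of the same order, which is optimal already in Euclidean space, and we construct random retractions onto the given points.
The latter extend Lipschitz maps and round solutions of convex total variation problems to a prescribed set of labels.
All results derive from a substitute for Gaussian noise, built from the pairing that defines the Fenchel conjugate on the cotangent bundle and evaluated at a moving base point.
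The argument applies to every metric space of bounded average distortion.
In particular, it yields distortion $O(p\sqrt{\ln n})$ for $n$ points of $L_p$, $p\ge 2$.
\end{abstract}

\noindent\textbf{Keywords.} Hadamard manifold, Fenchel conjugate function, metric embedding, random partition, Lipschitz extension

\smallskip
\noindent\textbf{AMS subject classifications.} 46B85, 53C23, 51F30, 49N15

\section{Introduction}
\label{sec:introduction}

Linear functionals play three roles in convex analysis: they define conjugate functions, they separate sets, and they provide coordinates.
On a Hadamard manifold $\cM$, their closest relatives are the functions $q\mapsto\dual{\xi}{\log_p q}$, where $(p,\xi)$ belongs to the cotangent bundle.
A duality theory based on these functions was developed in \cite{BHSTV} for a fixed base point $p$.
Silva Louzeiro, Bergmann and Herzog \cite{SBH} then recognized that $p$ should range over the whole manifold.
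In this way they obtained a Fenchel--Moreau theorem for geodesically convex functions and a strict separation theorem for two convex sets.
A main motivation for this line of work is the processing of manifold-valued data; see \cite{LSKC,WDS} for examples and \cite{Bacak} for background.

These theorems are qualitative.
They leave open how faithfully $n$ data points on $\cM$ can be represented by linear means, if the answer may not depend on the dimension, the curvature or the diameter of the data.
A single tangent space does not suffice, since already in the hyperbolic plane it can distort distances by a factor of order $\sqrt n$; see Example~\ref{ex:tangent}.

Metric geometry offers three standard ways to make the question precise.
The first is the distortion of the best embedding into a Hilbert space, which is $O(\ln n)$ for every $n$-point metric space \cite{Bourgain85}.
The second is random separation.
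The points are split at random into cells of diameter at most $\Delta$, and any two points $x,y$ should be separated with probability at most $\sigma\,d(x,y)/\Delta$.
One can always achieve $\sigma=O(\ln n)$ \cite{Bartal}, while $\sigma=O(\sqrt{\ln n})$ is possible in Euclidean space \cite{CCGGP}.
The third is the loss incurred when a Lipschitz map with values in a Banach space is extended from the data to the ambient space.
It is $O(\ln n/\ln\ln n)$ in general and $O(\sqrt{\ln n})$ in Euclidean space \cite{LeeNaor}.

Nonpositive curvature alone does not help with the first two problems.
Gromov \cite{Gromov} and Kondo \cite{Kondo} found Hadamard spaces that contain expander graphs with bounded distortion, so $\ln n$ is the true order in that class; see also \cite[Sec.~2.2]{BacakSurvey}.
Manifolds contain no such graphs, because the logarithmic map at a barycenter is nonexpansive and preserves the variance \cite{Wang,IN}.
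This controls distances on average, but it says nothing about an individual pair of points.
For a fixed manifold which is homogeneous or has pinched negative curvature, better bounds follow from the finiteness of the Nagata dimension \cite{LS}, with constants that depend on the manifold.
As far as we know, the bounds for arbitrary metric spaces were the best ones valid uniformly for all Hadamard manifolds.

Two further lines of work are close to ours.
In \cite{ANNRW,KNT}, control on average is converted into data-dependent partitions for nearest neighbor search, which concerns pairs of points at one prescribed distance.
Naor and Ren \cite{NaorRen} treat the three problems above for $n$ points of $L_p$, $p>2$.
They obtain distortion $p^3(\ln n)^{1/2+o(1)}$, the bound $O(p^2\sqrt{\ln n})$ for separation and extension, and analogous bounds for doubling subsets.
Their proofs use the Mazur map and an induction on scales.

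In this paper we prove the bound $O(\sqrt{\ln n})$, with a universal constant, for all three problems on every Hadamard manifold; see Theorems~\ref{thm:embedding}, \ref{thm:separation} and~\ref{thm:retraction}.
The embedding is defined and Lipschitz on the entire manifold.
For separation and extension, $n$ can be replaced by the doubling constant of the data, so that infinite sets are covered as well.
The separation theorem is optimal up to the value of the constant.
We do not know whether the same is true of the embedding theorem on manifolds.

The proofs rest on a single construction, Theorem~\ref{thm:kernel}.
To an unknown point $x$ we attach a sequence of noisy observations of $\log_{p_k}x$, where $p_k$ is the barycenter of the data weighted by their likelihood so far.
Nearby points produce similar observations, since logarithmic maps are nonexpansive.
On the other hand, every observation reveals an amount of information proportional to $d^2(x,p_k)$, and there is only $\ln n$ to be learned.
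Thus the base point has to move, as in \cite{SBH}, and the data determine where it moves.
The ingredients of this idea are known.
It is a version of feedback coding for the Gaussian channel \cite{SK,KZZ} and of Eldan's stochastic localization \cite{Eldan,EAM}, and its potential function is that of private multiplicative weights \cite{HR}.
What is new here is its use to compare metrics.

The construction needs nothing more than embeddings which preserve distances on average.
We therefore obtain, as an additional result, a general passage from the average case to the worst case: if an $n$-point metric space has quadratic average distortion $D$ into Hilbert space for all choices of weights, then it embeds with distortion $O(D\sqrt{\ln n})$.
For $L_p$ this improves the three $n$-point bounds of \cite{NaorRen} to $O(p\sqrt{\ln n})$.

We proceed in the following order.
Section~\ref{sec:preliminaries} collects the required facts on Hadamard manifolds and on probability measures.
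The Gaussian kernels are constructed in Section~\ref{sec:kernels}.
Section~\ref{sec:linearization} contains the embedding theorem.
In Section~\ref{sec:separation} we prove the separation and retraction theorems and apply them to total variation problems.
Other metric spaces are treated in Section~\ref{sec:general}, and Section~\ref{sec:conclusions} lists open questions.

\section{Preliminaries on Hadamard Manifolds and Relative Entropy}
\label{sec:preliminaries}

This section fixes the notation and recalls the standard results that we use.
We write $t_+=\max\{t,0\}$.
The letter $C$ denotes universal constants, which we have not tried to optimize.

\subsection{Convex Analysis on Hadamard Manifolds}

Let $\cM$ be a Hadamard manifold, that is, a complete, simply connected Riemannian manifold of nonpositive sectional curvature, and let $m$ be its dimension.
The logarithmic map $\log_p\colon\cM\to\cT_p\cM$ is the inverse of the exponential map.
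By the law of cosines for nonpositive curvature, it satisfies
\begin{equation}\label{eq:log}
	\norm{\log_p x}=d(p,x)
	\quad\text{and}\quad
	\norm{\log_p x-\log_p y}\le d(x,y)
	\quad\text{for all } p,x,y\in\cM .
\end{equation}
We fix a smooth orthonormal frame on $\cM$ and use it to identify all tangent and cotangent spaces with $\R^m$.
The duality pairing $\dual{\xi}{X}$ then becomes the standard inner product.

A finitely supported probability measure $\mu$ has a unique \emph{barycenter} $p$, the minimizer of $\sum_z\mu(z)\,d^2(\cdot,z)$.
The optimality condition reads
\begin{equation}\label{eq:barycenter}
	\sum_z\mu(z)\log_p z=0 .
\end{equation}
Barycenters exist in every Hadamard space.
If $U$ and $V$ are random points with finitely many values, then the distance between the barycenters of their laws is at most $\E\,d(U,V)$; see \cite[Thm.~6.3]{Sturm}.
In particular, the barycenter depends continuously on the weights.

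Following \cite{SBH}, the \emph{Fenchel conjugate} of $F\colon\cM\to\R\cup\{+\infty\}$ is
\begin{equation}\label{eq:conjugate}
	F^*(p,\xi)=\sup_{q\in\cM}\bigl\{\dual{\xi}{\log_p q}-F(q)\bigr\}
	\quad\text{for }(p,\xi)\in\cT^*\cM .
\end{equation}

The \emph{doubling constant} of a nonempty compact metric space $S$ is the least integer $\lambda\ge2$ such that every closed ball of $S$ is covered by $\lambda$ closed balls of $S$ with half the radius.
Compact subsets of $\cM$ have a finite doubling constant, and $\lambda\le n$ holds when $S$ consists of $n\ge2$ points.
Whenever a subset $S$ is under consideration, we write
\[
	\delta(x):=d(x,S).
\]

\subsection{Relative Entropy and Hellinger Distance}

For probability measures $P$ and $Q$, let $\KL(P\,\|\,Q)=\int\ln(\mathrm{d}P/\mathrm{d}Q)\dd P$ denote the relative entropy, which is $+\infty$ unless $P$ is absolutely continuous with respect to $Q$.
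It is jointly convex, it does not increase when the same measurable map is applied to both measures, and it obeys the chain rule.
For Gaussian measures with means $a,b$ and covariance $\eta I$ it equals $\norm{a-b}^2/(2\eta)$.
See \cite{PW} for these facts.

The \emph{Hellinger distance} $h(P,Q)$ is the $L^2$-distance between the square roots of the densities of $P$ and $Q$ with respect to a common dominating measure.
For every measurable $g\ge0$ we have
\begin{equation}\label{eq:hellinger}
	h^2(P,Q)\le\KL(P\,\|\,Q),
	\qquad
	\int g\dd|P-Q|\le h(P,Q)\bigl(\norm{g}_{L^2(P)}+\norm{g}_{L^2(Q)}\bigr).
\end{equation}
The first inequality follows from $\ln t\le t-1$, and the second from the Cauchy--Schwarz inequality.
Applying the second one to $|g-\frac12|$, we find
\begin{equation}\label{eq:bounded}
	\Bigl|\int g\dd P-\int g\dd Q\Bigr|\le h(P,Q)
	\quad\text{whenever } 0\le g\le1 .
\end{equation}

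\subsection{Simultaneous Sampling}

We need to draw samples from many distributions at once, in such a way that similar distributions usually give the same sample.
The following device is a form of the rounding scheme of Kleinberg and Tardos \cite{KT}.

\begin{lemma}\label{lem:sampling}
Let $N$ be a countable set, and let $w_x\colon N\to[0,1]$, $x\in\cX$, be a family of functions with $0<|w_x|:=\sum_z w_x(z)\le1$.
Then there are random points $\pi(x)\in N$ on a common probability space such that $w_x(\pi(x))>0$ always holds, $\pi(x)$ has the law $w_x/|w_x|$, and
\[
	|w_x|\;\E\,c(\pi(x),\pi(y))
	\le\sum_{z\in N}(w_x-w_y)_+(z)\,\E\,c(z,\pi(y))+\sum_{z\in N}(w_y-w_x)_+(z)\,\E\,c(\pi(x),z)
\]
for all $x,y\in\cX$ and all $c\colon N\times N\to[0,\infty)$ that vanish on the diagonal.
\end{lemma}

\begin{proof}
Take a Poisson process on $N\times(0,1)\times(0,\infty)$ whose intensity is the product of the counting measure and two Lebesgue measures.
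We regard the last coordinate as time.
Let $\pi(x)$ be the first coordinate of the earliest point that falls into $U_x=\{(z,u):u<w_x(z)\}$.
On the null event that there is no such point, assign a fixed element of the support of $w_x$.
Then $\pi(x)$ has the stated law.

The earliest point $(z,u)$ in $U_x\cup U_y$ is uniformly distributed on this set, whose measure is at least $|w_x|$.
If it lies in $U_x\cap U_y$, then $\pi(x)=\pi(y)$.
If it lies in $U_x\setminus U_y$, then $\pi(x)=z$, while $\pi(y)$ is determined by the later points of the process and thus keeps its unconditional law.
The remaining case is symmetric.
Summing over $z$ gives the inequality.
\end{proof}

\section{Gaussian Kernels on Hadamard Manifolds}
\label{sec:kernels}

In Euclidean space, one can blur a point by adding Gaussian noise of variance $1/t$.
The blurred versions of $x$ and $y$ have relative entropy $\frac t2\norm{x-y}^2$, and yet each of $n$ given points can be recovered from its blurred version up to an error of order $\sqrt{(\ln n)/t}$, in any dimension.
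In this section we construct a replacement on $\cM$ which has both properties.

\subsection{Smoothed Fenchel Conjugate}

We replace the supremum in \eqref{eq:conjugate} by a soft maximum.

\begin{definition}
Let $S\subset\cM$ be finite and nonempty, and let $F\colon S\to\R$.
The \emph{smoothed conjugate} of $F$ is
\[
	F^\circ(p,\xi):=\ln\sum_{z\in S}\exp\bigl(\dual{\xi}{\log_p z}-F(z)\bigr)
	\quad\text{for }(p,\xi)\in\cT^*\cM .
\]
The \emph{Gibbs measure} $\mu_F$ is the probability measure on $S$ proportional to $e^{-F}$.
\end{definition}

If $F$ is extended by $+\infty$ outside of $S$, then $F^*\le F^\circ\le F^*+\ln|S|$.
For a suitable base point, the smoothed conjugate has no linear term in $\xi$.

\begin{lemma}\label{lem:conjugate}
Suppose that $\diam S\le R$, and let $p$ be the barycenter of $\mu_F$.
Then $d(p,z)\le R$ holds for all $z\in S$, and
\[
	F^\circ(p,\xi)\le F^\circ(p,0)+\tfrac12R^2\norm{\xi}^2
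	\quad\text{for all }\xi\in\cT_p^*\cM .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:barycenter} we have $\log_pz=\sum_{z'}\mu_F(z')(\log_pz-\log_pz')$, so that \eqref{eq:log} gives the first claim.
Under $\mu_F$, the variable $T(z)=\dual{\xi}{\log_pz}$ therefore has mean zero and absolute value at most $a=R\norm{\xi}$.
Convexity of the exponential function on $[-a,a]$ yields $\E\,e^T\le\cosh a\le e^{a^2/2}$.
Since $\ln\E\,e^T=F^\circ(p,\xi)-F^\circ(p,0)$, this is the second claim.
\end{proof}

\subsection{Construction of the Kernels}

The next theorem is the basis of all that follows.
The right-hand side of \eqref{eq:accuracy} is the Moreau envelope of $F$ with parameter $1/s$.

\begin{theorem}\label{thm:kernel}
Let $S\subset\cM$ be finite and nonempty, let $F\colon S\to\R$ satisfy $\sum_{z\in S}e^{-F(z)}\le1$, and let $0<\varepsilon<1$.
Then there are probability measures $K_t(x)$ on $\cM$, for $t\ge0$ and $x\in\cM$, piecewise constant in $t$, such that
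\begin{align}
	\KL\bigl(K_t(x)\,\|\,K_t(y)\bigr)&\le\frac t2\,d^2(x,y),\label{eq:stability}\\
	\frac{1-\varepsilon}{2}\int_0^s\!\!\int_{\cM}d^2(x,\cdot)\dd K_t(x)\dd t&\le\min_{z\in S}\Bigl\{F(z)+\frac s2\,d^2(x,z)\Bigr\}\label{eq:accuracy}
\end{align}
hold for all $x,y\in\cM$ and all $s,t\ge0$.
\end{theorem}

\begin{proof}
Choose $R>0$ with $\diam S\le R$ and put $\eta=\varepsilon/R^2$.
Given a sequence $\xi_0,\xi_1,\ldots\in\R^m$, we set $F_0=F$ and define recursively
\begin{equation}\label{eq:recursion}
\begin{aligned}
	p_k&:=\text{the barycenter of }\mu_{F_k},\\
	u_k(q)&:=\dual{\xi_k}{\log_{p_k}q}-\tfrac\eta2\norm{\log_{p_k}q}^2&&\text{for }q\in\cM,\\
	F_{k+1}(z)&:=F_k(z)-u_k(z)&&\text{for }z\in S .
\end{aligned}
\end{equation}
Thus $p_k$ is a continuous function of $\xi_0,\dots,\xi_{k-1}$ alone.
For $x\in\cM$, let $\Prob_x$ be the law of the random sequence in which $\xi_k$, given its predecessors, is Gaussian with mean $\eta\log_{p_k}x$ and covariance $\eta I$.
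We define $K_t(x)$ as the law of $p_{\lfloor t/\eta\rfloor}$ under $\Prob_x$.

By the chain rule and \eqref{eq:log}, the relative entropy between the laws of $(\xi_0,\dots,\xi_{k-1})$ under $\Prob_x$ and under $\Prob_y$ is
\[
	\frac\eta2\sum_{j<k}\E_x\norm{\log_{p_j}x-\log_{p_j}y}^2\le\frac{k\eta}{2}\,d^2(x,y).
\]
Since $p_k$ is the same function of these variables in both cases, \eqref{eq:stability} follows.

To prove \eqref{eq:accuracy}, we fix $x$ and estimate the expectation of
\[
	Y_k:=\sum_{j<k}u_j(x)-\ln Z_k,
	\qquad\text{where}\quad
	Z_k:=\sum_{z\in S}e^{-F_k(z)},
\]
from both sides.
All variables involved are integrable, since the points $p_k$ stay within distance $R$ of $S$ by Lemma~\ref{lem:conjugate}.
Write $\E^k$ for the expectation under $\Prob_x$ given $\xi_0,\dots,\xi_{k-1}$, and put $X_k=\log_{p_k}x$.
For every $q\in\cM$, the formulas for the mean and the exponential moments of a Gaussian vector give
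\begin{equation}\label{eq:moments}
	\E^k u_k(q)=\tfrac\eta2\norm{X_k}^2-\tfrac\eta2\norm{X_k-\log_{p_k}q}^2,
	\qquad
	\E^k e^{u_k(q)}=\exp\dual{\eta X_k}{\log_{p_k}q}.
\end{equation}

For the upper bound, let $z\in S$.
We have $\ln Z_k\ge-F_k(z)=-F(z)+\sum_{j<k}u_j(z)$.
The first identity in \eqref{eq:moments} and \eqref{eq:log} therefore imply
\begin{equation}\label{eq:upper}
	\E_xY_k\le F(z)+\sum_{j<k}\E_x\bigl(u_j(x)-u_j(z)\bigr)\le F(z)+\frac{k\eta}2\,d^2(x,z).
\end{equation}

For the lower bound, note that $\ln Z_k=F_k^\circ(p_k,0)$, while the second identity in \eqref{eq:moments} shows that $\ln\E^kZ_{k+1}=F_k^\circ(p_k,\eta X_k)$.
Jensen's inequality and Lemma~\ref{lem:conjugate} yield
\[
	\E^k\ln Z_{k+1}-\ln Z_k\le\tfrac12R^2\eta^2\norm{X_k}^2=\tfrac{\varepsilon\eta}{2}\norm{X_k}^2 .
\]
Since $\E^ku_k(x)=\frac\eta2\norm{X_k}^2$ and $Y_0=-\ln Z_0\ge0$, we conclude that
\begin{equation}\label{eq:lower}
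	\E_xY_k\ge\frac{1-\varepsilon}{2}\sum_{j<k}\eta\,\E_x\norm{\log_{p_j}x}^2
	=\frac{1-\varepsilon}{2}\sum_{j<k}\eta\,\E_x\,d^2(x,p_j).
\end{equation}
Together, \eqref{eq:upper} and \eqref{eq:lower} prove \eqref{eq:accuracy} for $s=k\eta$.
For fixed $z$, both sides are affine in $s$ between consecutive multiples of $\eta$, so the inequality holds for all $s\ge0$.
\end{proof}

\begin{remark}
When $\cM=\R^m$, the average of the vectors $p_j+\xi_j/\eta$, $j<k$, equals $x$ plus Gaussian noise of variance $1/(k\eta)$.
The measure $\mu_{F_k}$ is the corresponding posterior distribution and $p_k$ is its mean.
Hence \eqref{eq:recursion} reduces to stochastic localization in the form described in \cite{EAM}.
On a curved manifold the observations belong to different cotangent spaces and cannot be averaged.
They can, however, be added as functions on $\cM$, which is what \eqref{eq:recursion} does.
\end{remark}

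\subsection{Kernels of a Prescribed Scale}

For separation and retraction we need kernels which take values in $S$ and have a given accuracy.
We obtain them by passing from coarse to fine scales, as is done in \cite{NaorRen} for partitions of $L_p$.

\begin{proposition}\label{prop:scale}
Let $S\subset\cM$ be nonempty and compact with doubling constant $\lambda$.
Put $\ell=2048\ln\lambda$ and $B=74$.
For every $r>0$ there are a finite set $N_r\subset S$ and probability measures $Q_r(x)$ on $N_r$, $x\in\cM$, such that
\begin{equation}\label{eq:scale}
	\KL\bigl(Q_r(x)\,\|\,Q_r(y)\bigr)\le\ell\,\frac{d^2(x,y)}{r^2}
	\quad\text{and}\quad
	\int d^2(x,\cdot)\dd Q_r(x)\le B\bigl(r^2+\delta^2(x)\bigr)
\end{equation}
hold for all $x,y\in\cM$.
\end{proposition}

\begin{proof}
Let $N_r$ be a maximal subset of $S$ whose points have mutual distances larger than $r$.
If $r\ge\diam S$, then $N_r$ is a single point and \eqref{eq:scale} is clear.
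By induction, it remains to construct $Q_r$ from $Q_{2r}$.

Fix $o\in N_{2r}$.
For $i\ge0$, the ball of radius $2^ir$ around $o$ in $S$ is covered by $\lambda^{i+1}$ balls of radius $r/2$, so it contains at most $\lambda^{i+1}$ points of $N_r$.
The function $F_o(z)=\bigl(2+4\,d^2(o,z)/r^2\bigr)\ln\lambda$ on $N_r$ thus satisfies
\[
	\sum_{z\in N_r}e^{-F_o(z)}\le\lambda^{-1}+\sum_{i\ge1}\lambda^{i-1-4^i}\le\frac12+\sum_{i\ge1}2^{-4i}<1 .
\]
Apply Theorem~\ref{thm:kernel} to $N_r$ and $F_o$ with $\varepsilon=\frac12$, and let $K^o(x)$ be the average of $K_t(x)$ over $0\le t\le s:=\ell/r^2$.
Let $Q^o(x)$ be the image of $K^o(x)$ under a Borel map $\theta\colon\cM\to N_r$ which selects a nearest point.
We define
\[
	Q_r(x):=\sum_{o\in N_{2r}}Q_{2r}(x)(\{o\})\,Q^o(x).
\]
By \eqref{eq:stability} and convexity, $\KL(Q^o(x)\,\|\,Q^o(y))\le\frac s2d^2(x,y)$.
The chain rule then gives
\[
	\KL\bigl(Q_r(x)\,\|\,Q_r(y)\bigr)\le\Bigl(\frac{\ell}{4r^2}+\frac{\ell}{2r^2}\Bigr)d^2(x,y),
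\]
which proves the first inequality.

For the second one, put $z=\theta(x)$ and $a=d(x,z)\le r+\delta(x)$.
From \eqref{eq:accuracy} we obtain
\[
	\int d^2(x,\cdot)\dd K^o(x)\le\frac4sF_o(z)+2a^2\le\frac{8r^2+32\,d^2(x,o)+32a^2}{2048}+2a^2 .
\]
Every $p\in\cM$ satisfies $d(x,\theta(p))\le d(x,p)+d(p,z)\le2d(x,p)+a$, and hence
\begin{equation}\label{eq:projection}
	d^2(x,\theta(p))\le8\,d^2(x,p)+2a^2 .
\end{equation}
Using $a^2\le2(r^2+\delta^2(x))$, we arrive at
\[
	\int d^2(x,\cdot)\dd Q^o(x)\le\tfrac18\,d^2(x,o)+37\bigl(r^2+\delta^2(x)\bigr).
\]
The mean of $d^2(x,o)$ under $Q_{2r}(x)$ is at most $4B(r^2+\delta^2(x))$.
Since $B/2+37=B$, the claim follows.
\end{proof}

\section{Linearization on Hadamard Manifolds}
\label{sec:linearization}

A map from a finite metric space into a Hilbert space has \emph{distortion} at most $L$ if, after rescaling, it contracts no distance and expands none by more than the factor $L$.
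We first illustrate why one tangent space cannot give small distortion.

\begin{example}\label{ex:tangent}
Take $n$ equally spaced points on a circle of radius $\rho$ in the hyperbolic plane.
As $\rho\to\infty$, the ratios of their mutual distances tend to one.
Among $n$ points of $\R^2$, on the other hand, a comparison of areas shows that the largest distance exceeds the smallest one by a factor of order at least $\sqrt n$.
For large $\rho$, the map $\log_p$ therefore has distortion of order at least $\sqrt n$ on these points, for every choice of $p$.
\end{example}

The following theorem is our main result.
Its proof uses the square roots of the densities of $K_t(x)$ as coordinates.
Contributions from different scales are combined according to the amount of information gained, in the spirit of measured descent \cite{KLMN}.

\begin{theorem}\label{thm:embedding}
Let $\cM$ be a Hadamard manifold and let $S\subset\cM$ consist of $n\ge2$ points.
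Then there are a Hilbert space $\cH$ and a map $\Phi\colon\cM\to\cH$ such that
\begin{alignat*}{2}
	\norm{\Phi(x)-\Phi(y)}&\le C\sqrt{\ln n}\;d(x,y)&\quad&\text{for all }x,y\in\cM,\\
	\norm{\Phi(x)-\Phi(y)}&\ge d(x,y)&&\text{for all }x\in S,\ y\in\cM .
\end{alignat*}
In particular, $S$ embeds into $\cH$ with distortion at most $C\sqrt{\ln n}$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:kernel} with $F\equiv\ln n$ and $\varepsilon=\frac12$.
For $j\in\Z$ we define
\[
	P_j(x):=2^{-j}\int_{2^j}^{2^{j+1}}K_t(x)\dd t,
	\qquad
	\rho_j(x):=\Bigl(\int d^2(x,\cdot)\dd P_j(x)\Bigr)^{1/2}.
\]
Fix $x_0\in S$.
By \eqref{eq:stability} and convexity, $\KL(P_j(x)\,\|\,P_j(y))\le2^jd^2(x,y)$.
Hence $P_j(x)$ has a density with respect to $P_j(x_0)$.
Its square root $e_j(x)$ is a unit vector in $\cH_j=L^2(P_j(x_0))$, and \eqref{eq:hellinger} gives
\begin{equation}\label{eq:ej}
	\norm{e_j(x)-e_j(y)}=h\bigl(P_j(x),P_j(y)\bigr)\le2^{j/2}d(x,y).
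\end{equation}

Inequality \eqref{eq:accuracy} with $s=2^{J+1}$ reads
\[
	\sum_{j\le J}2^j\rho_j^2(x)\le4\ln n+4\cdot2^J\delta^2(x)
	\quad\text{for all }J\in\Z .
\]
Call $J$ \emph{active} for $x$ if $\rho_J(x)>4\delta(x)$.
For such an index, the term $j=J$ alone shows that $12\cdot2^J\delta^2(x)\le4\ln n$, so the right-hand side is at most $6\ln n$.
Consequently,
\begin{equation}\label{eq:budget}
	\sum_{j\text{ active for }x}2^j\rho_j^2(x)\le6\ln n
	\quad\text{for all }x\in\cM .
\end{equation}

Let $I$ be the set of pairs $(r,j)$ such that $r$ is an integer power of two, $j\in\Z$ and $2^jr^2\ge1/100$.
For $(r,j)\in I$ we put
\begin{gather*}
	a_{r,j}(x):=\int\min\Bigl\{\frac{d(x,\cdot)}{r},1\Bigr\}\dd P_j(x),
	\qquad
	b_{r,j}(x):=\Bigl(a_{r,j}(x)-\frac1{16}-\frac{4\delta(x)}{r}\Bigr)_+,\\
	\Phi_{r,j}(x):=r\,b_{r,j}(x)\,e_{j+1}(x)\in\cH_{j+1}.
\end{gather*}
The map $\Phi$ has the coordinate $1000\,\delta(x)$ and the coordinates $1000\,(\Phi_{r,j}(x)-\Phi_{r,j}(x_0))$, $(r,j)\in I$, in the orthogonal sum of the corresponding spaces.
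The upper bound below shows in particular that these coordinates are square summable.

\emph{Upper bound.}
Let $x,y\in\cM$ and $d=d(x,y)$.
By \eqref{eq:bounded} and \eqref{eq:ej} we have $|a_{r,j}(x)-a_{r,j}(y)|\le d/r+2^{j/2}d$.
As $1/r\le10\cdot2^{j/2}$ on $I$, it follows that $|b_{r,j}(x)-b_{r,j}(y)|\le51\cdot2^{j/2}d$.
Together with $0\le b_{r,j}\le1$ and \eqref{eq:ej}, this gives
\[
	\norm{\Phi_{r,j}(x)-\Phi_{r,j}(y)}^2\le53^2\,2^jr^2d^2 .
\]
The left-hand side vanishes unless $b_{r,j}(q)>0$ for $q=x$ or $q=y$.
In that case
\[
	\rho_j(q)\ge r\,a_{r,j}(q)>\frac r{16}+4\delta(q),
\]
so $j$ is active for $q$ and $r<16\rho_j(q)$.
The sum of $r^2$ over all powers of two below $16\rho_j(q)$ is at most $342\rho_j^2(q)$.
We conclude from \eqref{eq:budget} that
\[
	\sum_{(r,j)\in I}\norm{\Phi_{r,j}(x)-\Phi_{r,j}(y)}^2
	\le C\,d^2\sum_{q\in\{x,y\}}\ \sum_{j\text{ active for }q}2^j\rho_j^2(q)
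	\le12\,C\,d^2\ln n .
\]
The remaining coordinate is Lipschitz with constant $1000$.

\emph{Lower bound.}
Let $x\in S$, $y\in\cM$ and $d=d(x,y)>0$.
If $\delta(y)\ge d/1000$, then the first coordinate of $\Phi$ suffices.
Otherwise, let $r$ be the power of two with $2r\le d<4r$.
Then $4\delta(y)/r<1/32$ and $\delta(x)=0$, so that
\begin{equation}\label{eq:ab}
	\bigl(a_{r,j}(q)-\tfrac3{32}\bigr)_+\le b_{r,j}(q)\le\bigl(a_{r,j}(q)-\tfrac1{16}\bigr)_+
	\quad\text{for }q\in\{x,y\},\ (r,j)\in I .
\end{equation}
Since $\delta(x)=0$, \eqref{eq:budget} shows that $\rho_j(x)\to0$ as $j\to\infty$.
Hence there is a smallest $j$ with $(r,j)\in I$ and $\min\{a_{r,j}(x),a_{r,j}(y)\}\le\frac18$.
We distinguish two cases.

Suppose first that $\max\{a_{r,j}(x),a_{r,j}(y)\}\ge\frac14$.
By \eqref{eq:ab}, the numbers $b_{r,j}(x)$ and $b_{r,j}(y)$ differ by at least $\frac3{32}$.
As $e_{j+1}$ takes values in the unit sphere, we get $\norm{\Phi_{r,j}(x)-\Phi_{r,j}(y)}\ge3r/32$.

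Suppose now that the maximum is smaller than $\frac14$.
Every point of $\cM$ has distance at least $r$ from $x$ or from $y$.
Thus the integral of $\min\{d(x,\cdot)/r,1\}$ with respect to $P_j(y)$ is at least $1-a_{r,j}(y)$, and \eqref{eq:bounded} yields
\[
	\norm{e_j(x)-e_j(y)}\ge1-a_{r,j}(y)-a_{r,j}(x)\ge\tfrac58 .
\]
Comparing with \eqref{eq:ej} and using $d<4r$, we find $2^{j-1}r^2>25/2048>1/100$, that is, $(r,j-1)\in I$.
By the minimality of $j$, both $a_{r,j-1}(x)$ and $a_{r,j-1}(y)$ exceed $\frac18$.
By \eqref{eq:ab}, both $b_{r,j-1}(x)$ and $b_{r,j-1}(y)$ exceed $\frac1{32}$.
For unit vectors $e,e'$ and real numbers $\alpha,\beta$ one has $\norm{\alpha e-\beta e'}^2=(\alpha-\beta)^2+\alpha\beta\norm{e-e'}^2$.
Therefore,
\[
	\norm{\Phi_{r,j-1}(x)-\Phi_{r,j-1}(y)}\ge r\cdot\frac1{32}\cdot\frac58=\frac{5r}{256}.
\]
In both cases one of the maps $\Phi_{r,j}$, $\Phi_{r,j-1}$ separates $x$ and $y$ by more than $d/1000$, which finishes the proof.
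\end{proof}

\begin{remark}
The Johnson--Lindenstrauss lemma \cite{JL} reduces the dimension of the image of $S$ to $O(\ln n)$ at the cost of a constant factor in the distortion.
Moreover, a Euclidean embedding of nearly optimal distortion can be computed from the pairwise distances by semidefinite programming \cite{LLR}.
Theorem~\ref{thm:embedding} is thus also a guarantee for that algorithm on manifold-valued data.
\end{remark}

\section{Random Separation and Retraction on Hadamard Manifolds}
\label{sec:separation}

The separation theorem of \cite{SBH} places a hypersurface between two convex sets.
Here we separate all distant pairs of points of $S$ at once, while keeping most nearby pairs together.
The proofs in this section use only \eqref{eq:scale}, with $B\ge1$ and $\ell\ge\ln2$, and they produce the constant $C\sqrt{B\ell}$.

\subsection{Random Separation}

\begin{theorem}\label{thm:separation}
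Let $\cM$ be a Hadamard manifold, let $S\subset\cM$ be nonempty and compact with doubling constant $\lambda$, and let $\Delta>0$.
Then there is a random partition of $S$ into finitely many cells of diameter at most $\Delta$ such that
\[
	\Prob(x\text{ and }y\text{ lie in different cells})\le C\sqrt{\ln\lambda}\;\frac{d(x,y)}{\Delta}
	\quad\text{for all }x,y\in S .
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:scale} with $r=\Delta/(8\sqrt B)$.
Let $\chi\colon[0,\infty)\to[0,1]$ be equal to $1$ on $[0,\Delta/4]$, equal to $0$ on $[\Delta/2,\infty)$ and affine in between.
For $x\in S$ and $z\in N_r$ we put
\[
	w_x(z):=\chi(d(x,z))\,Q_r(x)(\{z\}).
\]
By \eqref{eq:scale} and Markov's inequality, the points at distance more than $\Delta/4$ from $x$ have $Q_r(x)$-measure at most $16Br^2/\Delta^2=\frac14$.
Hence $|w_x|\ge\frac34$.

Let $\pi$ be given by Lemma~\ref{lem:sampling}, and take its fibers as cells.
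Since $d(x,\pi(x))<\Delta/2$ always holds, the cells have diameter at most $\Delta$.
We use the lemma with $c$ equal to one off the diagonal, followed by \eqref{eq:hellinger} with $g=1$, and obtain
\begin{align*}
	\tfrac34\,\Prob\bigl(\pi(x)\ne\pi(y)\bigr)
	&\le\sum_{z}|w_x(z)-w_y(z)|
	\le2\,h\bigl(Q_r(x),Q_r(y)\bigr)+\frac{4\,d(x,y)}{\Delta}\\
	&\le\bigl(16\sqrt{B\ell}+4\bigr)\frac{d(x,y)}{\Delta}.\qedhere
\end{align*}
\end{proof}

\begin{remark}\label{rem:optimal}
It is known that the order of this bound cannot be improved even for $\cM=\R^m$; see \cite{CCGGP}.
For a short argument, take $S=\{0,1\}^m$ and $\Delta=\sqrt m/10$.
Each cell lies in a Hamming ball of radius $m/100$, so it has at most $2^{m/10}$ points.
By the edge-isoperimetric inequality, a set $A\subset S$ spans at most $\frac12|A|\log_2|A|$ edges of the cube.
Thus every admissible partition cuts at least nine tenths of the edges, and some edge is cut with probability at least $\frac9{10}$.
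The factor in front of $d(x,y)/\Delta$ must therefore be at least $\frac9{100}\sqrt m$, whereas $\ln\lambda\le\ln|S|=m\ln2$.
\end{remark}

\subsection{Random Retraction}

The projection onto a closed convex subset of $\cM$ is nonexpansive.
For a nonconvex set there need not be any continuous retraction.
The following result shows that a random one is almost nonexpansive in expectation.
We combine the scales by a partition of unity, as in \cite{LeeNaor}.

\begin{theorem}\label{thm:retraction}
Let $\cM$ be a Hadamard manifold and let $S\subset\cM$ be nonempty and compact with doubling constant $\lambda$.
Then there are random points $\pi(x)\in S$, $x\in\cM$, on a common probability space, each with a finitely supported law, such that $\pi(x)=x$ for $x\in S$ and
\[
	\E\,d(\pi(x),\pi(y))\le C\sqrt{\ln\lambda}\;d(x,y)
	\quad\text{for all }x,y\in\cM .
\]
\end{theorem}

\begin{proof}
For $j\in\Z$, let $\psi_j(x)$ be the piecewise affine function of $\delta(x)$ which equals $1$ for $\delta(x)=2^j$, vanishes unless $2^{j-1}<\delta(x)<2^{j+1}$, and is affine on the two intermediate intervals.
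Then $\psi_j$ is $2^{1-j}$-Lipschitz, and $\sum_j\psi_j=1$ holds on $\cM\setminus S$.
We abbreviate $Q^j=Q_{2^j}$ and apply Lemma~\ref{lem:sampling} to the probability measures
\[
	w_x:=\sum_j\psi_j(x)\,Q^j(x),\qquad x\in\cM\setminus S,
\]
on the countable set $\bigcup_jN_{2^j}$.
On $S$ we put $\pi(x)=x$.
Since $\psi_j(x)>0$ implies $2^j<2\delta(x)$, it follows from \eqref{eq:scale} that $\E\,d(x,\pi(x))\le3\sqrt B\,\delta(x)$ for all $x\in\cM$.

Let $x,y\in\cM$ with $\delta(y)\le\delta(x)$, and write $\delta=\delta(x)$ and $d=d(x,y)$.
If $d\ge\delta/2$, then the triangle inequality gives
\[
	\E\,d(\pi(x),\pi(y))\le6\sqrt B\,\delta+d\le13\sqrt B\,d .
\]

Now suppose that $d<\delta/2$, so that $\delta(y)>\delta/2$.
The indices $j$ that occur in $w_x$ or $w_y$ satisfy $\delta/4<2^j<2\delta$, and there are at most three of them.
For each of these, \eqref{eq:scale} shows that the function $d(x,\cdot)$ has $L^2$-norm at most $\sqrt{5B}\,\delta+d\le3\sqrt B\,\delta$ with respect to both $Q^j(x)$ and $Q^j(y)$.
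Put $g=d(x,\cdot)+3\sqrt B\,\delta$.
Then $\E\,d(z,\pi(x))$ and $\E\,d(z,\pi(y))$ are bounded by $g(z)$ for every $z$, and the $L^2$-norms of $g$ with respect to these measures are at most $6\sqrt B\,\delta$.
Lemma~\ref{lem:sampling} with the distance as cost function, together with \eqref{eq:hellinger} and \eqref{eq:scale}, yields
\begin{align*}
	\E\,d(\pi(x),\pi(y))
	&\le\int g\dd|w_x-w_y|\\
	&\le\sum_j|\psi_j(x)-\psi_j(y)|\int g\dd Q^j(x)+\sum_j\psi_j(y)\int g\dd|Q^j(x)-Q^j(y)|\\
	&\le3\cdot\frac{8d}{\delta}\cdot6\sqrt B\,\delta+\frac{4\sqrt\ell\,d}{\delta}\cdot12\sqrt B\,\delta
	=\bigl(144+48\sqrt\ell\,\bigr)\sqrt B\,d .\qedhere
\end{align*}
\end{proof}

Averaging over the retraction gives an extension theorem.
For arbitrary ambient metric spaces, the corresponding factor is of order $\ln\lambda$ \cite{LeeNaor}.

\begin{corollary}\label{cor:extension}
Let $\cM$ and $S$ be as in Theorem~\ref{thm:retraction}, and let $\mathcal Z$ be a Banach space or a Hadamard space.
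Then every $L$-Lipschitz map $f\colon S\to\mathcal Z$ has a $C\sqrt{\ln\lambda}\,L$-Lipschitz extension to $\cM$.
\end{corollary}

\begin{proof}
Let $\tilde f(x)$ be the mean, respectively the barycenter, of the law of $f(\pi(x))$.
Then $\tilde f=f$ on $S$, and the distance between $\tilde f(x)$ and $\tilde f(y)$ is at most $L\,\E\,d(\pi(x),\pi(y))$.
\end{proof}

\subsection{Application and Example}

We now return to the variational problems which motivate the duality theory of \cite{BHSTV,SBH}.
Let $(V,E)$ be a finite graph, for instance a pixel grid, and let $S\subset\cM$ be a set of $n\ge2$ labels.
Given data $f_v\in S$ and weights $\alpha_v,\beta_{uv}\ge0$, consider the total variation functional
\[
	J(\mathbf p):=\sum_{v\in V}\alpha_v\,d(p_v,f_v)+\sum_{uv\in E}\beta_{uv}\,d(p_u,p_v),
	\qquad\mathbf p\in\cM^V ,
\]
as studied in \cite{WDS}.
Minimizing $J$ over $\cM^V$ is a geodesically convex problem.
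Minimizing it over $S^V$ is a combinatorial one, namely an instance of the $0$-extension problem \cite{CKR}.
The next result bounds the gap between the two independently of the graph and of the manifold.

\begin{corollary}
We have $\min_{S^V}J\le C\sqrt{\ln n}\,\inf_{\cM^V}J$.
\end{corollary}

\begin{proof}
Let $\mathbf p\in\cM^V$, and let $\pi$ be as in Theorem~\ref{thm:retraction}.
Since $\pi(f_v)=f_v$, the random labeling $(\pi(p_v))_{v\in V}$ has expected cost at most $C\sqrt{\ln n}\,J(\mathbf p)$.
\end{proof}

When the dimension and the curvature are under control, the number of points becomes irrelevant.

\begin{example}
Suppose that the sectional curvatures of $\cM$ lie in $[-\kappa,0]$, and let $S$ be any nonempty closed subset of a ball of radius $\rho$.
To estimate $\lambda$, it suffices to consider balls of $S$ of radius $t\le4\rho$.
In such a ball, choose a maximal family of points with mutual distances larger than $t/2$.
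The balls of radius $t/4$ around them in $\cM$ are disjoint and lie in a ball of radius $5t/4$.
Volume comparison gives $\lambda\le5^me^{5m\sqrt\kappa\rho}$.
The constants in Theorems~\ref{thm:separation} and~\ref{thm:retraction} and in Corollary~\ref{cor:extension} are therefore at most
\[
	C\sqrt{m\,(1+\sqrt\kappa\,\rho)} .
\]
For symmetric positive definite $k\times k$-matrices with the affine invariant metric, this is $Ck\sqrt{1+\rho}$.
In contrast, pulling the ball back to the tangent space at its center distorts distances by a factor that grows exponentially in $\rho$ when $k\ge2$.
\end{example}

\section{Metric Spaces of Bounded Average Distortion}
\label{sec:general}

The manifold structure has entered only through \eqref{eq:log} and \eqref{eq:barycenter}.
In this section we show that these can be replaced by the following well-known notion; see \cite{Rabinovich,Naor14}.

\begin{definition}
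Let $\cX$ be a finite metric space with at least two points.
Its \emph{quadratic average distortion} $D(\cX)$ is the least $D\ge1$ such that, for every probability measure $w$ on $\cX$, there is a $1$-Lipschitz map $\varphi$ from $\cX$ into a Hilbert space with
\[
	\sum_{x,y}w(x)w(y)\norm{\varphi(x)-\varphi(y)}^2\ge\frac1{D^2}\sum_{x,y}w(x)w(y)\,d^2(x,y).
\]
\end{definition}

We first derive from it a substitute for the logarithmic map at a barycenter.

\begin{lemma}\label{lem:center}
Let $D=D(\cX)$.
For every probability measure $\mu$ on $\cX$ there are a point $p\in\cX$ and a $1$-Lipschitz map $\varphi\colon\cX\to\R^{|\cX|}$ such that
\[
	\sum_z\mu(z)\varphi(z)=0
	\quad\text{and}\quad
	\norm{\varphi(x)}\ge\frac{d(x,p)}{9D}\quad\text{for all }x\in\cX .
\]
The pair $(p,\varphi)$ can be chosen as a Borel function of $\mu$.
\end{lemma}

\begin{proof}
Put $a(x)=\sum_z\mu(z)d(x,z)$ and let $p$ minimize $a$.
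Then $d(x,p)\le a(x)+a(p)\le2a(x)$.
Since $2\sqrt{18}<9$, it suffices to achieve $\norm{\varphi(x)}^2\ge a^2(x)/(18D^2)$ for all $x$.

Call a map into a Hilbert space admissible if it is $1$-Lipschitz and has $\mu$-mean zero.
Its image spans a space of dimension at most $|\cX|$.
The vectors $(\norm{\varphi(x)}^2)_{x\in\cX}$ of admissible maps form a compact set, which is convex because $(\sqrt t\,\varphi_1,\sqrt{1-t}\,\varphi_2)$ is admissible along with $\varphi_1$ and $\varphi_2$.
By the minimax theorem, it is enough to find, for each probability measure $w$, an admissible $\varphi$ with $\norm{\varphi}_w^2\ge\norm{a}_w^2/(18D^2)$.
Here $\norm{\cdot}_w$ denotes the $L^2(w)$-norm.

Let $\sigma^2=\sum_{x,y}w(x)w(y)d^2(x,y)$.
If $\sigma\ge\norm{a}_w/3$, we take the map provided by the definition of $D$ for $w$ and subtract its $\mu$-mean.
Then $\norm{\varphi}_w^2$ is at least the variance of $\varphi$ under $w$, which is at least $\sigma^2/(2D^2)\ge\norm{a}_w^2/(18D^2)$.
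If $\sigma<\norm{a}_w/3$, we choose $q$ with $\norm{d(\cdot,q)}_w\le\sigma$ and take $\varphi=d(\cdot,q)-a(q)$.
As $a$ is $1$-Lipschitz, we have $\norm{a}_w\le a(q)+\sigma$, and thus
\[
	\norm{\varphi}_w\ge a(q)-\sigma\ge\norm{a}_w-2\sigma\ge\tfrac13\norm{a}_w .
\]

Finally, the triples $(\mu,p,\varphi)$ with the stated properties form a compact set.
The Kuratowski--Ryll-Nardzewski theorem provides a Borel selection.
\end{proof}

\begin{theorem}\label{thm:general}
Let $\cX$ be a finite metric space, let $D=D(\cX)$, and let $S\subset\cX$ have $n\ge2$ points.
Then $S$ embeds into a Hilbert space with distortion at most $CD\sqrt{\ln n}$.
Moreover, Theorems~\ref{thm:separation} and~\ref{thm:retraction} and Corollary~\ref{cor:extension} hold with $\cX$ in place of $\cM$ and $D\sqrt{\ln n}$ in place of $\sqrt{\ln\lambda}$.
\end{theorem}

\begin{proof}
We repeat the proof of Theorem~\ref{thm:kernel} with $F\equiv\ln n$ and $\varepsilon=\frac12$, replacing $(p_k,\log_{p_k})$ by the pair $(p_k,\varphi_k)$ which Lemma~\ref{lem:center} assigns to $\mu_{F_k}$.
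The map $\varphi_k$ is $1$-Lipschitz and has mean zero.
These are the only properties used for the estimate on $F^\circ$ in Lemma~\ref{lem:conjugate}, for \eqref{eq:stability} and \eqref{eq:upper}, and for the inequality in \eqref{eq:lower}.
The equality in \eqref{eq:lower} is replaced by the bound $\norm{\varphi_j(x)}^2\ge d^2(x,p_j)/(81D^2)$.
We obtain kernels on $\cX$ which satisfy \eqref{eq:stability} and
\begin{equation}\label{eq:general}
	\int_0^s\!\!\int d^2(x,\cdot)\dd K_t(x)\dd t\le A\Bigl(\ln n+\frac s2\,\delta^2(x)\Bigr),
	\qquad A:=324D^2 .
\end{equation}

For the embedding, we apply the proof of Theorem~\ref{thm:embedding} to points of $S$ only.
There $\delta=0$, and \eqref{eq:general} gives \eqref{eq:budget} with $A\ln n$ on the right-hand side.
Nothing else changes, so the distortion is at most $C\sqrt{A\ln n}$.

For the remaining claims, let $r>0$.
Average $K_t(x)$ over $0\le t\le(\ln n)/r^2$ and map the result to $S$ by a nearest point selection.
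By \eqref{eq:stability}, \eqref{eq:general} and \eqref{eq:projection} with $a=\delta(x)$, the resulting measures satisfy \eqref{eq:scale} with $\ell=\ln n$ and $B=8A$.
The proofs in Section~\ref{sec:separation} now give the constant $C\sqrt{B\ell}$.
\end{proof}

We combine this with two known estimates.
Naor \cite{Naor14} proved that finite subsets of $L_p$, $2\le p<\infty$, satisfy $D(\cX)\le Cp$.
Fujiwara and Toyoda \cite{FT} proved that complete $\mathrm{CAT}(0)$ cube complexes have Izeki--Nayatani invariant at most $\frac12$.
This means that for every finitely supported probability measure with barycenter $o$, there is a $1$-Lipschitz map $\varphi$ from its support into a Hilbert space with $\norm{\varphi}=d(\cdot,o)$ and $\norm{\E\,\varphi}^2\le\frac12\E\norm{\varphi}^2$.
For independent samples $Z,Z'$ we get
\[
	\E\norm{\varphi(Z)-\varphi(Z')}^2\ge\E\,d^2(Z,o)\ge\tfrac14\,\E\,d^2(Z,Z').
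\]
Hence $D(\cX)\le2$ holds for finite subsets of such complexes, measures without full support being handled by compactness.

\begin{corollary}\label{cor:Lp}
Let $S$ be a set of $n\ge2$ points in $L_p$, where $2\le p<\infty$.
Then $S$ embeds into a Hilbert space with distortion $Cp\sqrt{\ln n}$.
It has random partitions as in Theorem~\ref{thm:separation} with the factor $Cp\sqrt{\ln n}$.
Every $1$-Lipschitz map from $S$ into a Banach space or a Hadamard space has a $Cp\sqrt{\ln n}$-Lipschitz extension to $L_p$.
The same statements hold with $C\sqrt{\ln n}$ in every complete $\mathrm{CAT}(0)$ cube complex.
\end{corollary}

\begin{proof}
Only the extension to an infinite space needs an argument.
On each finite set $\cX\supset S$, the law of $\pi(x)$ is Lipschitz in $x$ with the stated constant for the Wasserstein distance $W_1$, and it is the Dirac measure at $x$ for $x\in S$.
The probability measures on $S$ form a compact set.
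By Tychonoff's theorem, there is a map with these two properties on the whole space.
We then take means or barycenters as in Corollary~\ref{cor:extension}.
\end{proof}

\begin{remark}
The dependence on $n$ in Theorem~\ref{thm:general} is optimal also for the embedding.
Planar graph metrics have bounded quadratic average distortion \cite{BLR}, and some of them require distortion of order $\sqrt{\ln n}$ \cite{NR}.
\end{remark}

\section{Conclusions}
\label{sec:conclusions}

We have shown that the pairing behind the Fenchel conjugate of \cite{SBH}, evaluated at adaptively chosen base points, linearizes $n$ points of any Hadamard manifold with a loss of only $O(\sqrt{\ln n})$.
For separation and Lipschitz extension, the resulting bounds have the same order as those known in Euclidean space.
Neither the dimension nor the curvature enters.

Several questions remain.
Binary trees in the hyperbolic plane require distortion of order $\sqrt{\ln\ln n}$ \cite{Bourgain86}, and we do not know where between this and $\sqrt{\ln n}$ the optimal bound for Hadamard manifolds lies.
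We have also not studied how efficiently the partitions and retractions can be sampled.
Finally, cones over graphs, which are responsible for the failure of our embedding and separation bounds in general Hadamard spaces, were recently used in \cite{Goodwin,Lytchak} to find three points whose closed convex hull is not compact.
It would be interesting to know whether Theorem~\ref{thm:kernel} leads to covering bounds for convex hulls in Hadamard manifolds that are uniform in the dimension and the curvature.

\end{document}
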